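\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qst}{Question}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\kbar}{\overline{k}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\nrd}{nrd}

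\begin{document}

\title[Wide tori and the $K$-theory of varieties]{Wide tori and the dimension filtration on the $K$-theory of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$K$-theory of varieties, birational automorphisms, algebraic tori}

\begin{abstract}
The $K$-theory spectrum of varieties is filtered by dimension, and Zakharevich's spectral sequence for this filtration relates its homotopy groups to groups of birational automorphisms. We prove that this spectral sequence does not degenerate at any finite page, over $\mathbb{C}$ and over every other field of characteristic $0$. For every $r$ we construct two smooth projective varieties, of some dimension $d$, whose classes agree in the Grothendieck ring although no chain of cut-and-paste relations in dimension at most $d+r$ connects them. The examples are built from tori attached to stably free ideals in definite quaternion orders. We use the minimal model programme to show that the action of such a torus can be recovered from every Mori fibration on its product with a variety of small dimension.
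\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many invariants of a variety are unchanged when it is cut into locally closed pieces and reassembled. The universal such invariant is the class in the \emph{Grothendieck ring} $K_0(\Var_k)$. Two varieties $X$ and $Y$ have the same class exactly when $X\sqcup W$ and $Y\sqcup W$ are piecewise isomorphic for some auxiliary variety $W$. Larsen and Lunts \cite{LL03} asked whether $W$ can always be omitted, and Borisov \cite{Bor18} showed that it cannot.

Zakharevich \cite{Zak17} explained this failure by means of the spectrum $K(\Var_k)$. It is filtered by the spectra $K(\Var_k^{\leq d})$ of varieties of dimension at most $d$. The $d$-th graded piece is the wedge of the spectra $\Sigma^\infty_+B\Bir(X)$ over the set $\Bir_d(k)$ of birational types of dimension $d$. In the resulting spectral sequence, $E^1_{0,d}=\Z[\Bir_d(k)]$, and $E^1_{1,d}$ contains the abelianisations of the groups $\Bir(X)$. The differentials
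\[
d_s\colon E^s_{1,d}\longrightarrow E^s_{0,d-s}
\]
are the successive obstructions to extending birational automorphisms to piecewise automorphisms. They determine which birational automorphisms come from $K_1(\Var_k^{\leq d})$, and which relations between birational types hold in the associated graded of $K_0(\Var_k)$.

The first differential has had several applications. Lin and Shinder \cite{LS24} showed that it is non-zero, and deduced that many Cremona groups are not generated by involutions. Azouri, Nanavaty and Pajwani \cite[\S7]{ANP26} use the vanishing of the boundary map on the plane Cremona group to study its involutions through $K_1(\Var_k)$. It is natural to hope that a bounded number of differentials controls the whole picture, which amounts to the following.

\begin{qst}\label{q:main}
Is there an integer $r$ such that varieties of dimension at most $d$ with equal classes in $K_0(\Var_k)$ always have equal classes in $K_0(\Var_k^{\leq d+r})$?
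\end{qst}

We answer this in the negative for every field of characteristic $0$, including the algebraically closed ones.

\begin{maintheorem}\label{main:A}
Let $k$ be a field of characteristic $0$ and let $r\geq0$. There are smooth projective $k$-varieties $X$ and $Y$, of the same pure dimension $d$, such that
\begin{enumerate}
\item $[X]=[Y]$ in $K_0(\Var_k)$;
\item $X\times\PP^r$ and $Y\times\PP^r$ are not birational;
\item $[X]-[Y]$ has infinite order in $K_0(\Var_k^{\leq d+r})$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{main:B}
Let $k$ be a field of characteristic $0$. The differential $d_s\colon E^s_{1,*}\to E^s_{0,*}$ is non-zero for infinitely many $s$, even after tensoring with $\Q$. In particular, the spectral sequence for $K(\Var_k)$ does not degenerate at any finite page.
\end{maintheorem}

\noindent\textbf{The geometric input.} Burke's involution on the graded Grothendieck ring \cite{Bur25} reduces (3) to (2). We therefore need stably birational varieties which remain non-birational after multiplying by $\PP^r$. The classical stably rational examples of \cite{BCSS85} do not suffice, since they become rational after multiplying by $\PP^2$ \cite{SB04}. We use instead tori in which no non-zero character pairs to a small value with a whole Galois orbit of non-zero cocharacters. We call them \emph{wide} (Definition \ref{def:wide}).

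\begin{maintheorem}\label{main:C}
For every $r$ there is an integer $w$ with the following property. Let $T$ be a $w$-wide torus over a field of characteristic $0$, and let $U$ be a geometrically integral variety of dimension at most $r$. If $X\to S$ is a Mori fibre space with $X$ birational to $T\times U$, then either $T$ acts faithfully on the generic fibre, or $S$ is birationally a rationally connected fibration over a variety with a faithful $T$-action.

Moreover, $T\times\PP^r$ is not birational to $V\times\PP^r$ for any Fano variety $V$ with canonical singularities and $h^0(V,-K_V)\geq2$.
\end{maintheorem}

The dimension of $T$ necessarily grows with $w$, so it is essential that all the constants in the proof depend on $r$ alone.

The proof draws on several earlier ideas. We pass between fibrations as in Hacon and McKernan's proof of the Sarkisov programme \cite{HM13}, and the constants come from Birkar's boundedness theorems \cite{Bir21,Bir23}. The use of log canonical thresholds on fibres follows Pukhlikov \cite{Puk05}. The description of invariant divisors is that of Altmann and Hausen \cite{AH06}. Step 2 of Proposition \ref{prop:lift} is an analogue for tori of the continuous global generation of Pareschi and Popa \cite{PP03}. The failure of cancellation for quaternion orders goes back to Swan \cite{Swa62}. Isomorphisms of tori were recently used by Ganz to obtain relations of a different kind in $K_0(\Var_k)$; see \cite{BL26}.

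\subsection{Outline of the paper}
Section \ref{sec:prelim} collects what we need about the graded Grothendieck ring and varieties of Fano type. It ends with a coarse form of the Sarkisov programme.

Section \ref{sec:wide} defines wide tori and constructs a wide torus which is stably birational to a torus that is far from wide. The argument is a count of ideal classes.

Section \ref{sec:actions} is the technical core. It shows that an action of a wide torus passes in both directions along contractions of varieties of Fano type.

Section \ref{sec:fibrations} deduces Theorem \ref{main:C}, and Section \ref{sec:K} proves Theorems \ref{main:A} and \ref{main:B}.

\subsection{Notation and conventions}
\begin{itemize}
\item All ground fields have characteristic $0$, and $\kbar$ is an algebraic closure of $k$.
\item A \emph{variety} is a reduced separated scheme of finite type. From Subsection \ref{sub:FT} to Section \ref{sec:fibrations}, varieties are geometrically integral.
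\item A \emph{contraction} is a morphism $f\colon X\to S$ of normal projective varieties with $f_*\OO_X=\OO_S$. A \emph{birational contraction} is a birational map whose inverse contracts no divisor.
\item We identify prime divisors over a variety with divisorial valuations. If $u$ restricts to $\mu_u\ord_y$ on a subfield, with $\mu_u>0$, we say that $u$ \emph{lies over} $y$.
\item We use the minimal model programme of \cite{BCHM10} over arbitrary fields of characteristic $0$, by running it Galois-equivariantly.
\item The number $\varepsilon$ is rational and lies in $(0,\frac12]$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The graded Grothendieck ring}
The group $K_0(\Var_k^{\leq d})$ is generated by the varieties of dimension at most $d$, modulo the cut-and-paste relations among them. The direct sum of these groups over all $d$ is a graded ring. Let $\tau$ and $\LL$ be the classes in degree $1$ of a point and of $\mathbb{A}^1$. Multiplication by $\tau$ is the natural map from degree $d$ to degree $d+1$, and the quotient by $\tau$ is $\bigoplus_d\Z[\Bir_d(k)]$.

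\begin{thm}[{\cite[Theorem 1.1]{Bur25}}]\label{thm:Burke}
The graded Grothendieck ring has an involution which exchanges $\tau$ and $\LL$, and which fixes the class in degree $d$ of every smooth projective variety of pure dimension $d$.
\end{thm}

\begin{lem}\label{lem:duality}
Let $X$ and $Y$ be smooth projective of pure dimension $d$. If $[X]-[Y]$ has finite order in $K_0(\Var_k^{\leq d+r})$, then $X\times\PP^r$ and $Y\times\PP^r$ are birational.
\end{lem}
\begin{proof}
The element $\tau^r([X]-[Y])$ has finite order, hence so does $\LL^r([X]-[Y])$. The image of the latter in the free abelian group $\Z[\Bir_{d+r}(k)]$ is therefore zero.
\end{proof}

\subsection{Varieties of Fano type}\label{sub:FT}
Let $V$ be a normal variety and $s$ a non-zero rational section of $\omega_V^{-l}$. For a prime divisor $u$ over $V$, put
\[
A_s(u)=1-\ord_u(s)/l,
\]
where the order is computed on a model on which $u$ is a divisor. This is the log discrepancy of $u$ for the sub-pair $(V,\Delta)$ with $\Delta=\frac1l\dv(s)$, and we also write it as $A_\Delta(u)$. The same section defines the \emph{crepant transform} of $\Delta$ on every birational model. A pair is \emph{$\varepsilon$-lc} if all its log discrepancies are at least $\varepsilon$.

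\begin{defn}
A normal projective variety $V$ is of \emph{$\varepsilon$-Fano type} if $-K_V$ is big and there is an effective $\Delta\sim_\Q-K_V$ such that $(V,\Delta)$ is $\varepsilon$-lc. An \emph{$\varepsilon$-fibration} is a contraction $X\to S$ with $\dim S<\dim X$ whose generic fibre is of $\varepsilon$-Fano type.
\end{defn}

A variety of $\varepsilon$-Fano type is rationally connected. Its section rings are finitely generated, and on a small $\Q$-factorialisation one can run a minimal model programme for any divisor \cite[Corollary 1.3.2]{BCHM10}. Birational contractions preserve $\varepsilon$-Fano type. In particular, the anticanonical model is an $\varepsilon$-lc Fano variety.

\begin{thm}[{\cite[Theorems 1.1 and 1.8]{Bir21}}]\label{thm:BAB}
Given $r$ and $\varepsilon$, there are positive integers $a,b,C$ such that the following hold for every $\varepsilon$-lc Fano variety $F$ of dimension at most $r$.
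\begin{enumerate}
\item The divisor $-aK_F$ is very ample of degree at most $C$, its section ring is generated in degree one with quadratic relations, and $h^0(-2aK_F)\leq C$.
\item If $\Delta,\Gamma\sim_\Q-K_F$ are effective and $(F,\Delta)$ is $\varepsilon$-lc, then $(F,\Delta+\frac1b\Gamma)$ is klt.
\end{enumerate}
\end{thm}

We next recall the canonical bundle formula. Let $V\to S$ be a contraction, and let $\Delta\sim_\Q-K_V$ be effective and klt on some projective model of the generic fibre. The \emph{discriminant} $B$ has coefficient
\[
B_y=1-\inf\{A_\Delta(u)/\mu_u : u\text{ lies over }y\}
\]
at a prime divisor $y$ over $S$. By \cite[Theorem 0.2]{Amb04}, the divisor $-K-B$ is nef on a sufficiently high model of $S$, and is compatible with pullback to higher models. In particular,
\begin{equation}\label{eq:disc}
\deg B\leq2\qquad\text{when }S=\PP^1.
\end{equation}

\begin{lem}\label{lem:base}
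Let $V$ be of $\varepsilon$-Fano type with boundary $\Delta$, and let $V\to S$ be a contraction. There is an effective $\Delta_S\sim_\Q-K_S$ with $A_{\Delta_S}(y)\geq\frac12(1-B_y)$ for all $y$. If $\dim V-\dim S\leq r$, then $S$ is of $\delta$-Fano type for some $\delta$ depending only on $r$ and $\varepsilon$.
\end{lem}
\begin{proof}
By \cite[Lemma 2.8]{PSh09}, there is a klt pair $(S,\Gamma)$ with $H=-K_S-\Gamma$ ample. Work on a high resolution, and write $\Gamma$ also for the crepant sub-boundary there. The divisor $(-K-B)+H$ is nef and big, so it is $\Q$-linearly equivalent to an effective divisor $D$ with $\Gamma+D$ sub-klt. Let $\Delta_S$ be the pushforward of $\frac12(B+\Gamma+D)$. It is effective because $B$ is effective on $S$, and it satisfies the stated inequality.

By \cite[Theorem 1.1]{Bir23}, the numbers $1-B_y$ have a positive lower bound depending only on $\varepsilon$ and the relative dimension. This gives the last assertion.
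\end{proof}

We also need the following consequence of \cite[Theorem 1.7]{PS14} and Castelnuovo--Mumford regularity.

\begin{thm}[Popa--Schnell]\label{thm:PS}
Let $(Y,\Theta)$ be a projective log canonical pair, $g\colon Y\to\PP^n$ a morphism, and $L$ a Cartier divisor with $L\sim_\Q\kappa(K_Y+\Theta)$ for an integer $\kappa\geq1$. Then $g_*\OO_Y(L)\otimes\OO(\kappa(n+1))$ is globally generated.
\end{thm}

\subsection{Connecting two fibrations}
We consider two \emph{moves} between $\varepsilon$-fibrations.
\begin{enumerate}
\item[(I)] Replace $X\to S$ by $X'\to S$, where $X\dashrightarrow X'$ is a birational contraction over $S$.
\item[(II)] Replace $X\to S$ by $X\to S'$, where $S\to S'$ is a contraction, possibly birational.
\end{enumerate}

\begin{prop}\label{prop:moves}
Two $\varepsilon$-fibrations with birational total spaces are connected through $\varepsilon$-fibrations by these moves and their inverses.
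\end{prop}
\begin{proof}
Let $X_1\to S_1$ and $X_2\to S_2$ be the fibrations. We first replace $X_i$ by the relative canonical model of a resolution over $X_i$. To see that this is an inverse of move (I), let $\pi\colon V^c\to V$ be the induced map of generic fibres. As $K_{V^c}$ is $\pi$-ample, the negativity lemma shows that crepant pullbacks of effective boundaries are effective. Apply this to the boundary $\Delta$ of $V$, and to $D$ where $\Delta\sim_\Q H+D$ with $H$ ample and $D$ effective. It follows that the crepant transform of $\Delta$ is effective and big, so $V^c$ is of $\varepsilon$-Fano type. We may thus assume that each $X_i$ is canonical.

Choose an ample $\Q$-divisor $H_i$ on $X_i$ such that $K_{X_i}+H_i$ is pseudo-effective but not big on the generic fibre. After adding to $H_i$ the pullback of a sufficiently ample divisor on $S_i$, the divisor $K_{X_i}+H_i$ is pseudo-effective, and its ample model is its relative ample model over $S_i$. Pull $H_1$ and $H_2$ back to a common resolution $Z$, and put
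\[
\mathcal P=\{(x,y)\in\mathbb R_{\geq0}^2 : x+y\leq2,\ K_Z+xH_1+yH_2\text{ is pseudo-effective}\}.
\]
This set does not contain the origin, and each $H_i$ is big and semiample. By \cite[Corollary 1.1.5]{BCHM10}, $\mathcal P$ is a rational polygon with a rational triangulation such that the divisors in each triangle have a common weak log canonical model, on which they are semiample. The non-big points form a boundary path $\Pi$ from $(1,0)$ to $(0,1)$. For a cell $\sigma$, let $X_\sigma$ be the ample model at its interior points. It is defined over $k$, and there is a contraction $X_\sigma\to X_{\sigma'}$ for each face $\sigma'$ of $\sigma$.

Suppose that $\sigma\not\subset\Pi$ and $\sigma'\subset\Pi$. Take a rational interior point $(x,y)$ of $\sigma'$, and a general $\Delta\sim_\Q xH_1+yH_2$ with $(Z,\Delta)$ $\frac12$-lc. The image of $\Delta$ on $X_\sigma$ is big and $\frac12$-lc, and its sum with the canonical divisor is pulled back from $X_{\sigma'}$. Hence $X_\sigma\to X_{\sigma'}$ is an $\varepsilon$-fibration.

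Replacing $\sigma$ by a face is move (I), and replacing $\sigma'$ by a face is move (II). Walking along $\Pi$ therefore connects all these fibrations. Finally, let $\sigma$ be the edge on the $x$-axis with vertex $\sigma'=(1,0)$. Since $X_1$ is canonical, $X_\sigma$ is a birational contraction of $X_1$, and we have morphisms $X_\sigma\to X_{\sigma'}\to S_1$. Two further moves reach $X_1\to S_1$, and the same applies at $(0,1)$.
\end{proof}

\section{Wide tori}\label{sec:wide}

Let $T$ be a torus of dimension $n>0$ over $k$, with character lattice $M$ and cocharacter lattice $N$. Let $G$ be the image of $\Gal(\kbar/k)$ in $\mathrm{GL}(M)$. For $v\in N$ and $x\in M_\Q$, put
\[
\|x\|_v=\max_{g\in G}|\langle x,gv\rangle|.
\]

\begin{defn}\label{def:wide}
Let $w$ be a positive integer. The torus $T$ is \emph{$w$-wide} if
\begin{enumerate}
\item $-1\in G$;
\item there is $\gamma\in G$, whose order has no prime factor at most $w$, such that $1-\gamma$ is an automorphism of $M$;
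\item $\|m\|_v>w$ for all non-zero $m\in M$ and $v\in N$.
\end{enumerate}
\end{defn}

Condition (2) gives $n\geq w$, and (3) shows that $M_\Q$ is an irreducible representation of $G$. The torus remains $w$-wide over the function field of any geometrically integral variety, since $G$ does not change.

\begin{lem}\label{lem:orbits}
Let $T$ be $w$-wide. In any $G$-subquotient of $M_\Q$ or $N_\Q$, the only element whose orbit has size at most $w$ is $0$.
\end{lem}
\begin{proof}
Such an element is fixed by $\gamma$. By the Cayley--Hamilton theorem, the inverse of $1-\gamma$ is an integral polynomial in $\gamma$, so $1-\gamma$ is invertible on every subquotient.
\end{proof}

Suppose that $M_\Q$ is irreducible and $-1\in G$, and let $v\in N$ be a shortest non-zero vector for a $G$-invariant Euclidean norm. The convex hull of $Gv$ has $0$ as its only interior lattice point. The cones over its faces define a toric Fano variety with canonical singularities. By descent, every $T$-torsor has a form of this variety as an equivariant compactification.

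\begin{prop}\label{prop:exist}
For every $w$ there are a finite group $G$ and two $G$-lattices of equal rank with the following property. For any Galois extension with group $G$, the tori $T$ and $T'$ with these cocharacter lattices are stably birational, $T$ is $w$-wide, and $T'$ is birational to a Fano variety $V'$ with canonical singularities and $h^0(-K_{V'})\geq2$.
\end{prop}
\begin{proof}
Let $p,q>w$ be distinct large odd primes and $\zeta$ a primitive $pq$-th root of unity. Let $F=\Q(\zeta+\zeta^{-1})$, of degree $d$ and discriminant $D$. The element $1-\zeta$ is a unit, and $\Q(\zeta)/F$ is unramified at all finite places. We have $d\geq pq/4$, and the formula for the cyclotomic discriminant gives $D\geq(pq/4)^d$. Put
\[
\Lambda=\Z[\zeta]\oplus\Z[\zeta]j,\qquad j^2=-1,\quad j\zeta j^{-1}=\zeta^{-1}.
\]
This is a maximal order in a totally definite quaternion algebra over $F$ which is split at all finite places. It is spanned by the group $G=\langle\zeta,j\rangle$ of order $4pq$. Every non-zero left ideal $N$ of $\Lambda$ satisfies (1) and (2) of Definition \ref{def:wide}, with $\gamma=\zeta$. We show that some $N$ with $N\oplus\Lambda\cong\Lambda^2$ also satisfies (3).

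By Eichler's theorem \cite[\S\S34--35]{Rei75}, we have $N\oplus\Lambda\cong\Lambda^2$ whenever $\nrd(N)$ has a totally positive generator. The mass of the set of all left ideal classes is $2\zeta_F(2)(2\pi)^{-2d}D^{3/2}h_F$ \cite[Theorem 26.1.5]{Voi21}. It is equally distributed over the narrow class group, since adelically the fibres of $\nrd$ are translates of each other. The narrow class number is at most $2^dh_F$, and each ideal class has mass at most $1$. The number of classes with $N\oplus\Lambda\cong\Lambda^2$ is therefore at least
\begin{equation}\label{eq:many}
(8\pi^2)^{-d}(pq/4)^{3d/2}.
\end{equation}

Suppose that (3) fails for $N$, so $\|m\|_v\leq w$ for some non-zero $m$ and $v$. The formula $f(x)=\sum_g\langle m,g^{-1}x\rangle g$ defines an injective $\Lambda$-linear map $N\to\Lambda$. Put $\alpha=f(v)$. Each real place of $F$ gives a two-dimensional irreducible representation of $G$, and Parseval's identity yields
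\[
4\operatorname{Tr}_{F/\Q}(\nrd\alpha)\leq|G|^2w^2.
\]
By the inequality of arithmetic and geometric means, the absolute norm of $\nrd\alpha$ is at most $R=(16pqw^2)^d$. Hence $[\Lambda:\Lambda\alpha]\leq R^2$. As $\Lambda\alpha\subset f(N)\subset\Lambda$, the module $N$ is isomorphic to a sublattice or an overlattice of $\Lambda$ of index at most $R$.

Both the $\Lambda$-sublattices and the $\Lambda$-overlattices, counted by index, have Dirichlet series $\zeta_F(2s)\zeta_F(2s-1)$. At $s=5/4$ this is at most $4^d$. So the number of classes failing (3) is at most
\[
2\cdot4^d(16pqw^2)^{5d/4},
\]
which is less than \eqref{eq:many} when $pq$ is large. We may therefore choose $N$ as required.

Let $T$ and $T'$ have cocharacter lattices $N$ and $\Lambda$, so that $T\times T'\cong T'\times T'$. The Sylow subgroups of $G$ are cyclic. By \cite[Theorem 1.5]{EM75} and \cite[Proposition 7.4]{CTS87}, there is a torus $T''$ such that $T'\times T''$ is rational. Multiplying by $T''$ shows that $T$ and $T'$ are stably birational.

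The element $1\in\Lambda$ is a shortest vector for the form $\operatorname{Tr}_{F/\Q}\circ\nrd$. Let $V'$ be the associated Fano compactification of $T'$. Let $m_p\colon\Z[\zeta_p]\to\Z$ send $1$ to $1$, $\zeta_p$ to $-1$ and the other $p$-th roots of unity to $0$, and define $m_q$ similarly. Extend $m_p\otimes m_q$ by zero on $\Z[\zeta]j$. This is a non-zero character with values in $\{0,\pm1\}$ on $G$. It is therefore a lattice point of the anticanonical polytope of $V'$, as is $0$.
\end{proof}

\section{Actions on varieties of Fano type}\label{sec:actions}

In this section we fix $r$ and $\varepsilon$, and $T$ is a $w$-wide torus of dimension $n$. The letter $C$, with or without a subscript, denotes a constant depending only on $r$ and $\varepsilon$. We assume that $w$ exceeds a suitable such constant. None of these constants depends on $n$ or on $k$.

\subsection{Pseudo-regular actions}
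A \emph{birational action} of $T$ on $V$ means a faithful action on a birational model of $V$. Put $Q=k(V)^T$ and $Q'=Q\otimes_k\kbar$. Then $k(V)$ is the function field of the \emph{generic orbit} $O$, which is a $T$-torsor over $Q$. By Hilbert's Theorem 90 we may write $O_{Q'}=\Spec Q'[M]$, with monomials $\chi^m$.

A prime divisor over $V_{\kbar}$ is \emph{ordinary} if it is a divisor of $O_{Q'}$. It is \emph{invariant} if it is fixed by $T(\kbar)$. An invariant divisor $u$ is a Gauss valuation, that is, $u(\sum h_m\chi^m)=\min_m u(h_m\chi^m)$.

\begin{defn}
A birational action on a normal projective variety $V$ is \emph{pseudo-regular} if every prime divisor of $V_{\kbar}$ is ordinary or invariant.
\end{defn}

In this case every ordinary divisor lies on $V_{\kbar}$. Indeed, if the divisor with equation $f$ did not, then $t^*f/f$ would be a non-constant regular function on $V_{\kbar}$ for general $t\in T(\kbar)$. It follows that $T$ acts on the spaces $H^0(V,-lK_V)$. If $\omega_T$ is an invariant top-degree form on $T$, a section of weight $m$ has the form $\chi^m\omega_T^{-l}\sigma$, where $\sigma$ is a rational section of $\omega^{-l}_{Q'/\kbar}$.

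\begin{defn}
An effective $\Q$-divisor $\frac1l\dv(f)$ on $O_{Q'}$ is \emph{$c$-thin} if there is a non-zero $v\in N$ such that $\|m-m'\|_v\leq cl$ for all exponents $m,m'$ of $f$.
\end{defn}

Wideness forces thin divisors to have very mild singularities. This gives the following criterion.

\begin{prop}\label{prop:thin}
Let $(V,\Delta)$ be a projective $\varepsilon$-lc pair with $\Delta\sim_\Q-K_V$, and let $T$ act birationally on $V$. Suppose that the positive part $\Gamma$ of the crepant transform of $\Delta$ on $O_{Q'}$ is $c$-thin, with $w\geq2c/\varepsilon$. Then the action is pseudo-regular.
\end{prop}
\begin{proof}
Write $\Gamma=\frac1l\dv(f)$ and put $\lambda=2/(\varepsilon l)$. Let $h$ be any non-zero Laurent polynomial with exponents in a sublattice $M'\subset M$, such that any two exponents differ by an element of norm at most $cl$. We claim that $\lambda\dv(h)$ is log canonical on the torus with character lattice $M'$. Reduce modulo a large prime $p$, and let $q$ be a power of $p$. Two exponents of $h^{\lfloor\lambda(q-1)\rfloor}$ differ by an element of norm less than $wq$, so they are distinct modulo $qM'$. Some Frobenius trace therefore sends this power of $h$ to a unit. Thus the pair is $F$-pure, and the claim follows from \cite[Theorem 3.7]{HW02}.

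Let $u$ be a divisor which is neither ordinary nor invariant. It suffices to show that $A_\Delta(u)>1$. Let $u_0$ be the Gauss valuation which agrees with $u$ on $Q'$ and on the monomials. If $u_0$ is trivial, then $u$ has a centre of codimension at least $2$ on $O_{Q'}$, and the claim gives $A_\Delta(u)\geq2(1-\varepsilon/2)>1$.

Otherwise, let $\mathcal X$ be the spectrum of $\{h\in Q'[M]:u_0(h)\geq0\}$. It is the toric scheme, over the valuation ring of $u|_{Q'}$, attached to a single ray. It is regular, and $\mathcal X\setminus O_{Q'}$ is a smooth divisor $E$ containing the centre of $u$. Moreover, $E$ is a torus over a field, with character lattice a sublattice of $M$. The closure of $l\Gamma$ meets $E$ in the divisor of an initial form of $f$. By the claim and inversion of adjunction \cite{Kaw07}, the pair $(\mathcal X,E+\frac2\varepsilon\Gamma)$ is log canonical near $E$. As $u\neq E$, the log discrepancy $A$ of $u$ for $(\mathcal X,E)$ is a positive integer. Hence
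\[
A_\Delta(u)\geq A+A_\Delta(E)\,u(E)-u(\Gamma)\geq(1-\tfrac\varepsilon2)A+\varepsilon>1.\qedhere
\]
\end{proof}

\subsection{The weights of anticanonical sections}
We now prove a converse to Proposition \ref{prop:thin}. It prevents the constants from accumulating along a chain of moves.

\begin{prop}\label{prop:weights}
Let $V$ be of $\varepsilon$-Fano type and of dimension at most $n+r$, with a pseudo-regular action of $T$. There is a primitive $v\in N$ such that $\|m\|_v\leq Cl$ for every $l$ and every weight $m$ of $H^0(V_{\kbar},-lK_V)$. In particular, every effective $\Delta\sim_\Q-K_V$ is $2C$-thin on the generic orbit.
\end{prop}
\begin{proof}
The set of weights is $G$-stable and $-1\in G$. It is therefore enough to find a non-zero $v\in N$ with $\langle m,v\rangle\geq-Cl$ for all weights.

An invariant divisor which is trivial on $Q'$ is the toric valuation of a primitive $v\in N$. A section $s$ of weight $m$ has $A_s(v)=-\langle m,v\rangle/l$. If such a divisor lies on $V_{\kbar}$, then $A_s(v)\leq1$ and we are done. Assume that none does. Since $\chi^m$ has a pole for $m\neq0$, we then have $Q\neq k$.

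An invariant divisor $E$ lying over a divisor $D$ of $Q'$ determines a vector $v_E\in\mu_E^{-1}N$ by $\langle m,v_E\rangle=\ord_E(\chi^m)/\mu_E$. For $s=\chi^m\omega_T^{-l}\sigma$ we have
\begin{equation}\label{eq:toroidal}
A_s(E)=\mu_E\bigl(A_\sigma(D)-\langle m,v_E\rangle/l\bigr).
\end{equation}

\emph{Step 1: the quotient.} Let $R=\bigoplus_lH^0(V,-lK_V)$ and $S=\Proj R^T$. Every invariant function is a ratio of two sections of the same weight, and we can multiply both by a conjugate section of opposite weight. Hence $k(S)=Q$, and $\dim S\leq r$. Since $\Spec R\to\Spec R^T$ is surjective, every prime divisor of $S_{\kbar}$ lies under an invariant divisor of $\Proj R_{\kbar}$, and so under one of $V_{\kbar}$.

By \eqref{eq:toroidal}, the elements of $R^T_l$ are sections of $-lK_S$. For sufficiently divisible $l$, they form the sum of a fixed divisor $lB$ and a very ample linear system. The log discrepancy of a divisor $D$ for the pair $(S,B)$ is the maximum of $A_\sigma(D)$ over all sections $\sigma$ of weight zero. Let $\Theta$ be $1/l$ times a general member of the very ample system, with $l\geq2$. Then $K_S+B+\Theta\sim_\Q0$.

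\emph{Step 2: divisors with few conjugates.} Let $D$ be a divisor over $S_{\kbar}$ whose stabiliser $H$ has index at most $w$ in $\Gal(\kbar/k)$. We claim that its log discrepancy for $(S,B)$ is at least $\varepsilon$.

The invariant divisors $E$ over $D$ with $\mu_E=1$ form an $N$-torsor on which $H$ acts. The barycentre of an orbit defines an $H$-fixed element of $N_\Q/N$, which vanishes by Lemma \ref{lem:orbits}. So some such $E$ is fixed by $H$. Take the section which defines an $\varepsilon$-lc boundary on $V$. One of its weight components $s$ has $A_s(E)\geq\varepsilon$. The product of the $H$-conjugates of $s$ has the same log discrepancy at $E$, and has weight zero by Lemma \ref{lem:orbits}. The claim now follows from \eqref{eq:toroidal}.

\emph{Step 3: the pair $(S,B+\Theta)$ is $\varepsilon$-lc.} On a log resolution over $k$, define a boundary $B'$ as follows. Truncate the coefficients of $B$ at $1-\varepsilon$, and give every exceptional divisor the coefficient $1-\varepsilon$. Let $Y$ be a minimal model over $S$ for the $\varepsilon$-lc boundary $B'+\Theta$, and let $B_Y$ be the crepant pullback of $B$. By the negativity lemma, $Z=B_Y-B'$ is effective. Its components have coefficient $1-\varepsilon$ in $B'$ and log discrepancy less than $\varepsilon$ for $(S,B)$.

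Suppose that $Z\neq0$. Then $K_Y+B'+\Theta\sim_\Q-Z$ is not pseudo-effective, so a minimal model programme over $k$ ends with a Mori fibre space on which some component of $Z$ is horizontal. The geometric generic fibre is an $\varepsilon$-lc Fano variety of dimension at most $r$. By Theorem \ref{thm:BAB}(1), an effective anticanonical $\Q$-divisor on it has a bounded number of components of coefficient at least $\frac12$. Our component of $Z$ thus has at most $w$ geometric components, contradicting Step 2. Hence $Z=0$, as required.

\emph{Step 4: the vector $v$.} We now work over $\kbar$. Let $E$ be an invariant divisor of $V$, lying over $D$. By \eqref{eq:toroidal}, the log discrepancy of $D$ is at most $1/\mu_E$. In particular $\mu_E\leq1/\varepsilon$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\Q$-factorial model $S_1\to S$ whose prime divisors are exactly these $D$. Since $\Theta$ is big, $S_1$ is of $\varepsilon$-Fano type.

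Fix a non-zero $m_0\in M$. For each $D$, choose a divisor $E(D)$ of $V$ over $D$ which minimises $\langle m_0,v_E\rangle$, and put
\[
L=\sum_D\langle m_0,v_{E(D)}\rangle D.
\]
This is a finite sum. If $eL+\dv(h)\geq0$ for some $e>0$, then $h\chi^{em_0}$ is a non-constant regular function on $V$, which is impossible. As $S_1$ is of Fano type, $L$ is not pseudo-effective.

An $L$-minimal model programme therefore ends with a Mori fibre space, whose general fibre is an $\varepsilon$-lc Fano variety of dimension at most $r$. Intersect general members of $|-aK|$ in a general fibre to obtain a curve. Its transform $\alpha$ is a member of a covering family of curves in the smooth locus of $S_1$, with $L\cdot\alpha<0$ and $-K_{S_1}\cdot\alpha\leq C$. Put
\[
v=\sum_D(D\cdot\alpha)\,v_{E(D)}.
\]
Then $\langle m_0,v\rangle<0$, so $v\neq0$, and $\lfloor1/\varepsilon\rfloor!\,v\in N$. For a section $\chi^m\omega_T^{-l}\sigma$ of $-lK_V$, equation \eqref{eq:toroidal} gives
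\[
\dv(\sigma)+\sum_D\langle m,v_{E(D)}\rangle D\geq0.
\]
Intersecting with $\alpha$ gives $\langle m,v\rangle\geq-Cl$.
\end{proof}

\subsection{The behaviour of actions under contractions}

\begin{lem}\label{lem:descend}
Let $V$ be as in Proposition \ref{prop:weights}, and let $V\to S$ be a contraction. Then $T$ preserves $k(S)$, and acts on it either trivially or faithfully.
\end{lem}
\begin{proof}
Since $Q'[M]$ is factorial, the pullback of an ample divisor on $S$ is linearly equivalent over $\kbar$ to an invariant divisor. Hence $\kbar(S)$ is generated by eigenfunctions. The weights of the eigenfunctions in $\kbar(S)$ form a $G$-stable subgroup $M'\subset M$. If $M'\neq0$, then it has finite index, so $\dim S\geq n$.

In that case the generic fibre of $V\to S$ has dimension at most $r$. By Theorem \ref{thm:BAB}(1), its space of sections of $-aK$ has bounded dimension and defines a birational map. Over $\kbar$ this space is graded by $M/M'$. The weights which occur form a $G$-stable set of bounded size which generates $M/M'$. Lemma \ref{lem:orbits} gives $M'=M$.
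\end{proof}

The opposite direction is harder. We must show that a family of Fano type with small fibres is constant along the orbits of $T$.

\begin{prop}\label{prop:lift}
Let $V$ be of $\varepsilon$-Fano type and of dimension at most $n+r$, and let $V\to S$ be a contraction. If $T$ acts pseudo-regularly on $S$, then it acts pseudo-regularly on $V$.
\end{prop}
\begin{proof}
Fix an $\varepsilon$-lc boundary $\Delta\sim_\Q-K_V$. The fibres have dimension at most $r$, so by Lemma \ref{lem:base} we may apply Proposition \ref{prop:weights} to $S$. Let $v$ be the resulting vector. Let $Q=k(S)^T$, let $O$ be the generic orbit in $S$, and let $\Omega$ be an algebraic closure of $Q$. We extend scalars from $Q$ to $\Omega$ and write $O_\Omega=\Spec\Omega[M]$. The group $\Gal(\Omega/Q)$ still acts on $M$ through all of $G$.

For each ordinary divisor $y$ of $O_\Omega$, let $U_y$ be the non-empty set of divisors of $V$ which dominate it. Regard each $y\in Gv$ as a toric valuation. By Proposition \ref{prop:weights}, its log discrepancy for any effective anticanonical divisor on $S$ is bounded. By Lemma \ref{lem:base}, we can thus choose a finite non-empty set $U_y$ of divisors over $y$ such that $A_\Delta(u)\leq C\mu_u$ for $u\in U_y$. We make these choices Galois-equivariantly.

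Let $F$ be the anticanonical model of the generic fibre, over $\Omega(M)$. Let $a$ and $b$ be as in Theorem \ref{thm:BAB}, and put $R_l=H^0(F,-lK_F)$. Multiplying by $\omega_T^{-l}$, we regard the elements of $R_l$ as rational pluri-anticanonical forms on the total space. For $s\in R_l$, define
\[
\nu_y(s)=
\begin{cases}
\min_{u\in U_y}\ord_u(s)/\mu_u&\text{if $y$ is ordinary},\\
\min_{u\in U_y}\bigl(-lA_s(u)/\mu_u\bigr)&\text{if }y\in Gv.
\end{cases}
\]
These functions are ultrametric. They satisfy $\nu_y(ss')\geq\nu_y(s)+\nu_y(s')$, and $\nu_y(hs)=\ord_y(h)+\nu_y(s)$ for $h\in\Omega(M)$.

\emph{Step 1: an upper bound.} Each $v'\in Gv$ presents $\Omega(M)$ as the function field of a projective line over $\Omega(M\cap v'^\perp)$. Its points $0$ and $\infty$ are the valuations $\pm v'$. Its other closed points are ordinary divisors, and the degree of such a point is the width in the direction $v'$ of the Newton polytope of its equation. We claim that on each of these lines
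\begin{equation}\label{eq:upper}
\sum_y\deg(y)\,\nu_y(s)\leq Cl\qquad\text{for all non-zero }s\in R_l.
\end{equation}
Consider $\Delta'=(1-\frac1b)\Delta+\frac1{bl}\dv(s)$, which is effective and klt on $F$. Testing with the divisors in $U_y$ shows that its discriminant has coefficient at least $\nu_y(s)/bl$ at an ordinary $y$, and at least $\nu_y(s)/bl-C$ at $0$ and $\infty$. So \eqref{eq:upper} follows from \eqref{eq:disc}.

The conditions $\nu_y\geq0$ define a sheaf $\mathcal E_l$ on the line, with generic stalk $R_l$. By \eqref{eq:upper}, its invertible subsheaves have degree at most $Cl$. Hence $\mathcal E_l$ is a vector bundle, and
\begin{equation}\label{eq:degree}
\deg\mathcal E_l\leq Cl\dim R_l.
\end{equation}

\emph{Step 2: a supply of sections.} We say that a non-zero $s\in R_l$ has \emph{centre} $\theta\in M_\Q$, with \emph{error} $c$, if $\nu_y(s)\geq0$ for all ordinary $y$ and $\nu_y(s)\geq\langle\theta,y\rangle-c$ for all $y\in Gv$. We claim that $R_a$ is spanned by elements which have a centre with bounded error.

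Fix a toric compactification $\PP^n$ of $O_\Omega$ and a coordinate hyperplane $H$. Pull our family back along the $e$-th power map, so that the character lattice becomes $\frac1eM$. Let $g\colon Y\to\PP^n$ be a $T[e]$-equivariant smooth projective model of the result, and let $\Delta_Y$ be the crepant pullback of $\Delta$. We choose $Y$ so that its generic fibre $\widetilde F$ maps to $F$, all divisors over those in the sets $U_y$ appear on $Y$, and $\Delta_Y$ has simple normal crossings with the horizontal divisors exceptional over $F$.

Put $\kappa=ab$. We can choose a $T[e]$-invariant integral divisor $\Xi$ such that
\[
\Theta=(1+\tfrac1b)\Delta_Y+\tfrac1\kappa\Xi
\]
has simple normal crossings and coefficients in $[0,1]$, and such that
\begin{itemize}
\item $\Xi\leq0$ along every vertical divisor at which $\Delta_Y\geq0$;
\item $\Xi|_{\widetilde F}-aK_{\widetilde F/F}$ is effective and exceptional over $F$.
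\end{itemize}
The second condition can be met because $(1+\frac1b)\Delta_Y|_{\widetilde F}+\frac1bK_{\widetilde F/F}$ is the crepant pullback of the klt boundary $(1+\frac1b)\Delta_F$.

The divisor $L=-aK_Y+\Xi$ is $\Q$-linearly equivalent to $\kappa(K_Y+\Theta)$, and the generic stalk of $g_*\OO(L)$ is $R_a\otimes\Omega(\frac1eM)$. By Theorem \ref{thm:PS}, this stalk is spanned by global sections of $L+\kappa(n+1)g^*H$. We may take these to be eigenvectors for $T[e]$, hence of the form $\chi^{-\theta}s$ with $s\in R_a$ and $\theta\in\frac1eM$.

The cover is \'etale over $O_\Omega$, so the first condition on $\Xi$ gives $\nu_y(s)\geq0$ for ordinary $y$. Now let $y\in Gv$ and $u\in U_y$. Log discrepancies and orders of functions are both multiplied by the ramification index in the cover. The inequality $\Theta\leq1$ at a divisor over $u$ therefore gives
\[
-\frac{aA_s(u)}{\mu_u}\geq\langle\theta,y\rangle-(\kappa+a)\frac{A_\Delta(u)}{\mu_u}-\frac{\kappa(n+1)\ord_y(H)}{e}.
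\]
For large $e$ the last term is less than $1$. This proves the claim.

\emph{Step 3: comparing centres.} Let $l\in\{a,2a\}$, so that $\rho=\dim R_l$ is bounded. Suppose that $s_1,\dots,s_\rho$ is a basis of $R_l$ with centres $\theta_i$, and that $s=\sum h_is_i$ has centre $\theta$, all with bounded error. We claim that $h_i\in\Omega[M]$, and that
\begin{equation}\label{eq:compare}
\|m+\theta_i-\theta\|_v\leq C\qquad\text{for every exponent $m$ of $h_i$}.
\end{equation}
Let $c$ bound the errors. On the line attached to $v'$, the section $s_i$ defines a subsheaf
\[
\mathcal L_i=\OO\bigl(\lfloor\langle\theta_i,v'\rangle-c\rfloor\cdot0+\lfloor-\langle\theta_i,v'\rangle-c\rfloor\cdot\infty\bigr)\,s_i\subset\mathcal E_l
\]
of degree at least $-2c-2$. By \eqref{eq:degree}, the quotient $\mathcal E_l/\bigoplus\mathcal L_i$ has degree at most some constant $C_1$.

Suppose that the $s_i$ failed to generate the module $\{\nu_y\geq0\}$ at an ordinary divisor $y$. The equation of $y$ would then have width at most $C_1$ in every direction $v'\in Gv$. By wideness it would be a monomial, which is absurd. Hence $h_i\in\Omega[M]$. At the point $0$, the same bound gives $\ord_0(h_i)\geq\langle\theta-\theta_i,v'\rangle-C$. As $Gv=-Gv$, this proves \eqref{eq:compare}.

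\emph{Step 4: the family is constant.} Take a basis $s_i$ of $R_a$ as in Step 2. A Galois conjugate of $s_i$ has the conjugate centre, with the same error. By \eqref{eq:compare}, the $G$-orbit of $\theta_i$ in $M_\Q/M$ is covered by $\rho$ balls of radius $C$. Join two points of the orbit if their distance is at most $2C$. This divides the orbit into at most $\rho$ clusters, each of diameter at most $4\rho C$.

Non-zero elements of $M$ have norm greater than $w$, which is large. So each cluster has a lift to $M_\Q$ of the same diameter, unique up to translation by $M$, and hence a well-defined barycentre in $M_\Q/M$. The barycentres are permuted by $G$, and so vanish by Lemma \ref{lem:orbits}. After multiplying by monomials, we may thus assume that every $s_i$ has centre $0$, with error $C_2$.

By \eqref{eq:compare} and wideness, every element of $R_a$ with centre $0$ and error $C_2$ lies in the $\Omega$-span $W_a$ of the $s_i$. In particular, $W_a$ is Galois-stable. The products $s_is_j$ span $R_{2a}$ and have centre $0$. Choose a basis among them. By \eqref{eq:compare} again, the other products are $\Omega$-linear combinations of this basis. So the quadrics defining $F$ have constant coefficients in the coordinates $s_i$.

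By Galois descent, $V$ is birational to $O\times_QF_0$ for a $Q$-variety $F_0$. Let $T$ act through the first factor. For $l$ divisible by $a$, let $W_l$ be the $\Omega$-span of the monomials of degree $l/a$ in the $s_i$. Then $R_l=W_l\otimes\Omega(M)$.

\emph{Step 5: the boundary is thin.} Let $z\in R_l$ define $\Delta$, where $l$ is so large and divisible that $\dim W_{2l}\leq(2^r+1)\dim W_l$. Write $z=hz'$, where $h\in\Omega(M)$ and $z'\in W_l\otimes\Omega[M]$ has coprime coordinates. On the generic orbit of $O\times_QF_0$, the crepant transform of $\Delta$ is
\[
\tfrac1l\dv(z')+\sum_y\beta_y\,(y\times F_0),
\]
where $y$ runs over the ordinary divisors. We bound the widths of the positive parts of both terms in each direction $v'\in Gv$.

The discriminant of $\Delta$ has coefficient at least $\max(\beta_y,0)$ at an ordinary $y$, and at least $-C$ at $0$ and $\infty$. By \eqref{eq:disc}, the positive part of the second term has bounded width.

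Let $t$ be the width of $z'$. For some integer $c\leq Cl$, the bundle $\mathcal E_{2l}$ contains both
\[
\mathcal A=W_{2l}\otimes\OO(-c\cdot0-c\cdot\infty)\quad\text{and}\quad\mathcal B=zW_l\otimes\OO(-c\cdot0-c\cdot\infty).
\]
Since $F_0$ is geometrically integral, multiplication by $z'$ embeds $W_l\otimes\OO(-t-2c)$ in $\mathcal A$ as a subbundle. This subbundle contains $\mathcal A\cap\mathcal B$ and has the same rank. Hence
\[
\deg\mathcal E_{2l}\geq\deg\mathcal A+\deg\mathcal B-\deg(\mathcal A\cap\mathcal B)\geq-2c\dim W_{2l}+t\dim W_l.
\]
Comparing with \eqref{eq:degree} gives $t\leq Cl$. The positive part of $\Delta$ on the generic orbit is therefore $C$-thin, and Proposition \ref{prop:thin} completes the proof.
\end{proof}

\section{Fibrations birational to a product with a wide torus}\label{sec:fibrations}

\begin{defn}
Let $\mathcal W$ be the class of varieties which admit a dominant rational map, with geometrically rationally connected generic fibre, to a variety with a birational action of $T$. The generic fibre may be a point.
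\end{defn}

Members of $\mathcal W$ have dimension at least $n$. By \cite{GHS03}, the total space of a rationally connected fibration over a member of $\mathcal W$ is again in $\mathcal W$.

\begin{thm}\label{thm:dichotomy}
Given $r$ and $\varepsilon$, there is $w$ with the following property. Let $T$ be $w$-wide of dimension $n$, let $X\in\mathcal W$ have dimension at most $n+r$, and let $X\to S$ be an $\varepsilon$-fibration. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] The torus $T_{k(S)}$ acts pseudo-regularly on the generic fibre.
\item[(b)] The base $S$ lies in $\mathcal W$.
\end{enumerate}
\end{thm}
\begin{proof}
We argue by induction on $r$, for all $\varepsilon$ at once. For $r<0$ there is nothing to prove. Call a fibration \emph{good} if it satisfies (a) or (b).

There is at least one good $\varepsilon$-fibration birational to $X$. If $T$ acts birationally on $X$, compactify the generic orbit by a toric Fano variety with canonical singularities, as in Section \ref{sec:wide}. This gives (a). Otherwise, run a minimal model programme on a resolution of $X$ over a projective model of the variety on which $T$ acts. The resulting Mori fibre space satisfies (b). By Proposition \ref{prop:moves}, it remains to show that the moves and their inverses preserve goodness.

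Consider a move (I), from $X$ to $X'$. Condition (b) is unaffected, and (a) for $X$ implies (a) for $X'$ by definition. Suppose that (a) holds for $X'$. An $\varepsilon$-lc anticanonical boundary on the generic fibre of $X$ pushes forward to an effective anticanonical divisor on that of $X'$. It is thin on the generic orbit by Proposition \ref{prop:weights}, so Proposition \ref{prop:thin} gives (a) for $X$.

Now consider a move (II), given by $X\to S\to S'$. Let $V\to S_0$ be the induced contraction of generic fibres over $S'$. There are four cases.
\begin{itemize}
\item Suppose that $X\to S$ satisfies (a). The action is also a birational action on $V$, with the same generic orbit. An $\varepsilon$-lc anticanonical boundary on $V$ restricts to an effective anticanonical divisor on the generic fibre over $S$. Propositions \ref{prop:weights} and \ref{prop:thin} give (a) for $X\to S'$.
\item Suppose that $X\to S$ satisfies (b). If $S\to S'$ is birational, then $S'\in\mathcal W$. Otherwise, as $\dim X-\dim S\leq r$, Lemma \ref{lem:base} shows that $S\to S'$ is a $\delta$-fibration, with $\delta$ depending only on $r$ and $\varepsilon$. Moreover $\dim S\leq n+r-1$. By induction, either $S'\in\mathcal W$ or $T$ acts pseudo-regularly on $S_0$. In the second case, Proposition \ref{prop:lift} gives (a) for $X\to S'$.
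\item Suppose that $X\to S'$ satisfies (a), and apply Lemma \ref{lem:descend} to $V\to S_0$. If $T$ acts trivially on $k(S)$, then $X\to S$ satisfies (a). If it acts faithfully, then $S\in\mathcal W$.
\item Suppose that $X\to S'$ satisfies (b). Since $S_0$ is rationally connected, $S\in\mathcal W$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:C}]
Take $w>r$ large enough for Theorem \ref{thm:dichotomy} and Proposition \ref{prop:weights} with $\varepsilon=\frac12$, and larger than the constant $C$ of that proposition. The variety $T\times U$ lies in $\mathcal W$, and a Fano variety with canonical singularities is of $\frac12$-Fano type. A pseudo-regular action on a Fano variety is regular, since it comes from an action on the anticanonical ring. This proves the first assertion.

Suppose that $T\times\PP^r$ is birational to $V\times\PP^r$, and apply Theorem \ref{thm:dichotomy} to $V\times\PP^r\to\PP^r$. Since $r<n$, case (b) is impossible. So $T$ acts pseudo-regularly on $V_{k(\PP^r)}$. This variety has dimension $n$, so every weight space of $H^0(-K)$ has dimension at most $1$. By Proposition \ref{prop:weights} and wideness, the only possible weight is $0$. Hence $h^0(V,-K_V)\leq1$.
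\end{proof}

\section{Consequences for $K(\Var_k)$}\label{sec:K}

We now write $\LL$ also for the class of $\mathbb A^1$ in the ungraded ring. Ito, Miura, Okawa and Ueda \cite{IMOU19} construct smooth Calabi--Yau threefolds $Z$ and $Z'$, of Picard number one and of degrees $42$ and $14$, such that
\begin{equation}\label{eq:IMOU}
\LL\cdot([Z]-[Z'])=0.
\end{equation}
Birational Calabi--Yau varieties of Picard number one are isomorphic. The degrees therefore show that no Galois conjugate of $Z'$ is birational to $Z$.

\begin{proof}[Proof of Theorem \ref{main:A}]
Take $w$ as in Theorem \ref{main:C} and $G$ as in Proposition \ref{prop:exist}. Over $\kbar$, choose a connected $G$-cover of a smooth projective curve $\Sigma$ of positive genus. Let $k'/k$ be a finite extension over which this cover, the threefolds $Z$ and $Z'$, and the relation \eqref{eq:IMOU} are defined.

The cover gives stably birational tori $T$ and $T'$ over $k'(\Sigma)$. Let $P$ and $P'$ be smooth projective models of their function fields over $k'$. They are stably birational and of the same dimension, so $[P]-[P']$ is divisible by $\LL$, by weak factorisation \cite{LL03}. Taking products over $k'$, put
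\[
X=(Z\times P)\sqcup(Z'\times P'),\qquad Y=(Z\times P')\sqcup(Z'\times P).
\]
By \eqref{eq:IMOU}, we have
\[
[X]-[Y]=([Z]-[Z'])([P]-[P'])=0
\]
in $K_0(\Var_{k'})$. Regarding $X$ and $Y$ as $k$-varieties gives (1).

Suppose that (2) fails. Over $\kbar$, the variety $Z\times P\times\PP^r$ is then birational to a Galois conjugate of either $Z'\times P\times\PP^r$ or $Z\times P'\times\PP^r$. A birational map induces a birational map of maximal rationally connected quotients. The quotient of the source is $Z\times\Sigma$, since this variety is not uniruled.

In the first case, $Z\times\Sigma$ is birational to a conjugate of $Z'\times\Sigma$. Comparing the fibres of the Albanese maps shows that $Z$ is birational to a conjugate of $Z'$, which is impossible.

In the second case, identify the function fields of both quotients with $F=\kbar(Z\times\Sigma)$. On generic fibres we obtain a birational map over $F$ from $T_F\times\PP^r$ to $V\times\PP^r$. Here $V$ is obtained by a change of ground field from the Fano compactification of $T'$ in Proposition \ref{prop:exist}. It has canonical singularities and $h^0(-K_V)\geq2$. The $G$-cover stays connected over $F$, so $T_F$ is $w$-wide. This contradicts Theorem \ref{main:C}, and proves (2).

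Part (3) follows from (2) and Lemma \ref{lem:duality}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:B}]
Tensor everything with $\Q$. The exact couple of the filtration contains the exact sequences
\[
E^1_{1,d}\xrightarrow{\ \partial\ }K_0(\Var_k^{\leq d-1})\xrightarrow{\ \tau\ }K_0(\Var_k^{\leq d})\longrightarrow E^1_{0,d}\longrightarrow0.
\]
Given $r$, let $x=[X]-[Y]$ be as in Theorem \ref{main:A}. Then $\tau^rx\neq0$, while some power of $\tau$ kills $x$. Let $y$ be the last non-zero term of the sequence $\tau^ix$. We have $y=\partial e$ for some $e\in E^1_{1,*}$.

Let $s$ be the largest integer such that $y=\tau^{s-1}x'$ for some $x'$. Then $s>r$. The element $e$ survives to $E^s$, and $d_s(e)$ is the class of $x'$. If this class vanished, then $x'$ would lie in $\operatorname{im}\tau+\ker\tau^{s-1}$, and $y$ would be divisible by $\tau^s$. Hence $d_s\neq0$. As $r$ was arbitrary, the theorem follows.
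\end{proof}

\begin{rem}
The dimension $d$ in Theorem \ref{main:A} grows with $r$, and we do not know whether it can be kept bounded when $k=\mathbb C$. Since the constants in Birkar's theorems are not explicit, the proof does not identify the values of $s$ for which $d_s\neq0$.
\end{rem}

\end{document}
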